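\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ol}{\overline}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\div}{\operatorname{div}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title[Traveling graphs of forced mean curvature flow]{Classification of entire traveling graphs of the forced mean curvature flow in all dimensions}
\author{Claude}
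\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the entire graphs that move by vertical translation under mean curvature flow with a constant force. No growth, convexity or symmetry is assumed, and the dimension is arbitrary. A Bernstein argument with a multiplier gives a sharp global gradient estimate, from which we deduce that every such graph is convex. We then show that, for each speed larger than the force, the traveling graphs correspond one to one to the nonzero finite measures on the unit sphere. The correspondence is an order-preserving homeomorphism, and each graph stays within a uniform distance of a multiple of the logarithm of the Laplace transform of its measure. Finally, we determine when a traveling graph is unique given its asymptotic cone, and we describe the large time limits of nearby solutions of the flow.
\end{abstract}

\maketitle

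\section{Introduction}

Let $n\ge2$. We consider the forced mean curvature flow of entire graphs
\begin{equation}\label{flow}
U_t=\sqrt{1+|DU|^2}\,\div\left(\frac{DU}{\sqrt{1+|DU|^2}}\right)+\sqrt{1+|DU|^2}\qquad\text{in }\R^n\times(0,\infty),
\end{equation}
and its \emph{traveling graphs} $U(x,t)=u(x)+\lambda t$. Their profiles solve the additive eigenvalue problem
\begin{equation}\label{eq}
F[u]:=\tr\{a(Du)D^2u\}+v-\lambda=0\qquad\text{in }\R^n,
\end{equation}
where
\[
v=\sqrt{1+|Du|^2},\qquad a(p)=I_n-\frac{p\otimes p}{1+|p|^2}.
\]
Any nonzero constant force reduces to the force $1$ by a dilation and, if necessary, a reflection. By a solution of \eqref{eq} we mean a $C^2$ solution on all of $\R^n$. It is smooth by Schauder theory.

For $\lambda>1$ we set
\[
k=\sqrt{\lambda^2-1},\qquad \beta=\frac1{2\lambda},\qquad m=\beta k.
\]
The affine solutions of \eqref{eq} are $k\,\omega\cdot x+b$ with $\omega\in\Sph$ and $b\in\R$. Let $\cM$ be the set of nonzero finite nonnegative Borel measures on $\Sph$. For $\mu\in\cM$, let
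\begin{equation}\label{Wmu}
W_\mu(x)=\int_{\Sph}e^{m\,\omega\cdot x}\,d\mu(\omega),\qquad \ol u_\mu=\frac1\beta\log W_\mu.
\end{equation}
The function $W_\mu$ solves the linear equation
\begin{equation}\label{helm}
\Delta W=m^2W\qquad\text{in }\R^n.
\end{equation}
The function $\ol u_\mu$ is a superposition of affine solutions of \eqref{eq}, but in general it is only a supersolution.

We show that these superpositions nevertheless describe the whole solution set of \eqref{eq}. There are three points to prove: every solution has a measure, every measure has a solution, and the measure determines the solution. Subsection \ref{ss:lit} reviews earlier work, Subsection \ref{ss:res} states the results, and Subsection \ref{ss:ideas} explains the method.

\subsection{Literature}\label{ss:lit}
For curves in the plane, the traveling fronts of \eqref{flow} are lines and V-shaped curves. They and their stability were studied by Ninomiya and Taniguchi \cite{NT1,NT2}.

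In higher dimensions, the closest work is that of Monneau, Roquejoffre and Roussier-Michon \cite{MRR}, which we describe with our sign convention. For each $1$-homogeneous viscosity solution $u_\infty$ of the eikonal equation $|Du_\infty|=k$, they constructed a convex solution of \eqref{eq} with $u=u_\infty+o(|x|)$. The functions $\ol u_\mu$, and their use as one-sided barriers, come from that paper. When $n=2$ and $\mu$ is made of finitely many atoms and arcs, they obtained a solution with $u=\ol u_\mu+O(1)$. These are existence results. As far as we know, it has remained open for $n\ge2$ whether every solution of \eqref{eq} is convex, whether every measure gives rise to a solution, and how the solutions can be classified.

Equation \eqref{flow} is the geometric model for curved fronts of bistable reaction-diffusion equations, for which conical and pyramidal fronts were constructed in \cite{HMR,T}. For the Fisher--KPP equation, Hamel and Nadirashvili \cite{HN} built large families of fronts and entire solutions from measures. Without a force, \eqref{eq} becomes the equation of translating solitons. There, convexity and classification are delicate questions; see \cite{W,SX,DPW}.

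The use of a coercive force in the Bernstein method goes back to Lions and Souganidis \cite{LS}. Jang, Kwon, Mitake and Tran \cite{JKMT} combined it with a multiplier in order to treat nonconvex bounded domains. Jang \cite{J} extended the multiplier method to capillary-type boundary conditions and solved the additive eigenvalue problem on bounded domains, where the eigenvalue is unique and, for graphs, the profile is unique up to a constant. Our gradient estimate takes its mechanism from \cite{J}.

\subsection{Main results}\label{ss:res}
The first result assumes nothing about $u$ at infinity.

\begin{theorem}\label{thm:grad}
Let $\lambda\in\R$, and let $u$ be a solution of \eqref{eq}. Then $\lambda\ge1$, $u$ is convex, and
\[
|Du|\le\sqrt{\lambda^2-1}\qquad\text{in }\R^n.
\]
\end{theorem}

The affine solutions show that the bound is sharp. For $\lambda=1$, the theorem says that the only solutions are the constants.

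Let $\sigma$ be the uniform probability measure on $\Sph$, and write $W_\sigma(x)=\psi(|x|)$. The next theorem is our main result.

\begin{theorem}\label{thm:class}
Let $\lambda>1$. For every solution $u$ of \eqref{eq}, the weak limit
\begin{equation}\label{trace}
\mu[u]=\lim_{r\to\infty}\frac{e^{\beta u(r\omega)}}{\psi(r)}\,d\sigma(\omega)
\end{equation}
exists and belongs to $\cM$. The map $u\mapsto\mu[u]$ is a bijection from the set of all solutions of \eqref{eq} onto $\cM$. Its inverse $\mu\mapsto u_\mu$ has the following properties.

\noindent (i) There is a constant $C$, depending only on $n$ and $\lambda$, such that
\[
\ol u_\mu-C\le u_\mu\le\ol u_\mu\qquad\text{in }\R^n,\quad\text{for all }\mu\in\cM.
\]

\noindent (ii) $u_\mu\le u_{\mu'}$ in $\R^n$ if and only if $\mu\le\mu'$.

\noindent (iii) For $\mu_j,\mu\in\cM$, we have $\mu_j\to\mu$ weakly if and only if $u_{\mu_j}\to u_\mu$ locally uniformly.
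\end{theorem}

In general, the error in (i) does not tend to zero at infinity; see Example \ref{ex:pyramid}.

For a nonempty closed set $\Gamma\subset\Sph$, let $h_\Gamma(x)=k\max_{\omega\in\Gamma}\omega\cdot x$. We say that $u$ has the \emph{asymptotic cone} $h_\Gamma$ if $u(Rx)/R\to h_\Gamma(x)$ as $R\to\infty$.

\begin{corollary}\label{cor:cone}
Let $\lambda>1$.

\noindent (i) The solution $u_\mu$ has the asymptotic cone $h_{\supp\mu}$.

\noindent (ii) The difference $u_{\mu'}-u_\mu$ is bounded if and only if $\mu'=e^g\mu$ for some $g\in L^\infty(\mu)$.

\noindent (iii) The traveling graph with asymptotic cone $h_\Gamma$ is unique up to translations of $\R^{n+1}$ if and only if $\Gamma$ is affinely independent.
\end{corollary}

We call a function on $\R^n$ \emph{regular} if it is smooth and each of its derivatives of positive order is bounded.

\begin{corollary}\label{cor:time}
Let $\lambda>1$ and $\mu\in\cM$. Let $U$ be the solution of \eqref{flow} given by Lemma \ref{lem:cauchy} for a regular initial datum $U_0$ such that $U_0-\ol u_\mu$ is bounded. Then every sequence $t_j\to\infty$ has a subsequence along which $U(\cdot,t_j)-\lambda t_j$ converges locally uniformly to $u_{e^g\mu}$ for some $g\in L^\infty(\mu)$. If $u_\mu\le U_0\le\ol u_\mu$, then $U(\cdot,t)-\lambda t\to u_\mu$ locally uniformly as $t\to\infty$.
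\end{corollary}

All of these results concern graphs over the whole of $\R^n$. We do not treat traveling waves that are graphs over proper subdomains or that are not graphs.

\subsection{Discussion and main ideas}\label{ss:ideas}
The gradient estimate in \cite{J} rests on the following balance. Where a graph is steep, its mean curvature is close to minus the force. The squared norm of the second fundamental form is then bounded from below, and it pays for the derivatives of a multiplier. In \cite{J}, the multiplier keeps a maximum point away from the boundary.

Here the difficulty lies at infinity. Since no growth is assumed, there may be no maximum point at all. We therefore use the same balance in integrated form, with a multiplier that decays slowly in $x$ and is cut off in the height $u$. The cost of the cutoff tends to zero because $u$ is finite everywhere. Integral methods for gradient estimates go back to \cite{BDM}. Once the gradient is bounded, convexity follows from a tensor maximum principle in the style of \cite{H}, in which the force supplies a strictly signed term.

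The classification starts from the fact that $w=e^{\beta u}$ is a subsolution of \eqref{helm}, with an explicit nonnegative defect. By convexity, the average of the defect over $\partial B(x_0,r)$, weighted by $w$, is integrable in $r$, uniformly in $x_0$. This produces a least solution of \eqref{helm} above $w$, and hence a measure. The uniformity in $x_0$ gives uniqueness.

To realize a given measure, we need a lower barrier that stays close to $\ol u_\mu$. We split the sphere dyadically and superpose the pieces one generation at a time, as in \eqref{Wmu} but with an exponent slightly larger than $\beta$. The excess exponent makes the result almost a subsolution, while the total loss over all generations is finite. Nested sums of this kind are familiar from the generalized random energy model \cite{D}.

\subsection*{Organization of the paper}
Section \ref{sec:grad} contains the proof of Theorem \ref{thm:grad}, and Section \ref{sec:eigen} that of Theorem \ref{thm:class}. Section \ref{sec:cases} proves the corollaries and treats special cases. The two appendices record geometric identities and standard facts on quasilinear equations.

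\section{Gradient estimates}\label{sec:grad}

Let $u$ be a solution of \eqref{eq}, and let $\Sigma$ be its graph. We identify functions on $\Sigma$ with functions of $x$, and we write $\xi=Du/v$ and $a=a(Du)=I_n-\xi\otimes\xi$. The inverse metric of $\Sigma$ is $a$, and the area element is $v\,dx$. We denote the covariant derivative by $\nabla$, so that $\nabla f\cdot\nabla g=aDf\cdot Dg$. In particular, $|\nabla f|\le|Df|$ and $|\nabla u|\le1$.

The second fundamental form is $A=D^2u/v$, and \eqref{eq} says that the mean curvature is
\begin{equation}\label{H}
H=\div\xi=\frac\lambda v-1.
\end{equation}
Let $\cL=\Delta_\Sigma+\lambda\nabla u\cdot\nabla$. Since $aDu=\xi/v$, for functions $f$ we have
\begin{equation}\label{divform}
v\,\cL f=\div(v\,aDf)+\lambda\,\xi\cdot Df.
\end{equation}
The following lemma is proved in Appendix A.

\begin{lemma}\label{lem:id}
Let $s=1/v$. Then $\cL s=-|A|^2s$ and $\cL A=-|A|^2A-A^2$.
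\end{lemma}

\begin{proposition}\label{prop:grad}
We have $\lambda\ge1$, and $v\le\lambda$ in $\R^n$.
\end{proposition}

\begin{proof}
If $\lambda<1$, then $\div\xi\le\max\{\lambda,0\}-1<0$. Since $|\xi|<1$, the divergence theorem on a large ball gives a contradiction. Thus $\lambda\ge1$, and $|H|\le\lambda$.

Fix $K>\lambda$. We show that $v\le K$. Let $\delta=1-\lambda/K$. By \eqref{H},
\begin{equation}\label{coercive}
|H|\le1\quad\text{and}\quad|A|^2\ge\frac{H^2}n\ge\frac{\delta^2}n\qquad\text{on }\{v\ge K\}.
\end{equation}
Set
\[
\varepsilon=\frac\delta{4\sqrt n},\qquad q=\frac{16n\lambda}{\delta^2},\qquad\varphi(x)=e^{-\varepsilon|x|},\qquad\varphi_R=(\varphi-e^{-\varepsilon R})_+.
\]
The function $\varphi_R$ has compact support, $|D\varphi_R|\le\varepsilon\varphi$, and $\varphi_R\uparrow\varphi$ as $R\to\infty$.

\medskip
\emph{Step 1.} We estimate the weighted area of a horizontal slab.

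Test \eqref{H} with $\varphi_R^2\min\{(u-t)_+,1\}$, and let $R\to\infty$. This gives
\[
\int_{\{t<u<t+1\}}\varphi^2\frac{|Du|^2}v\,dx\le(2\varepsilon+\lambda)\int_{\{u>t\}}\varphi^2\,dx.
\]
Since $v\le1+|Du|^2/v$, the integral of $\varphi^2v$ over $\{t\le u\le t+1\}$ is at most a constant times $\int_{\{u\ge t\}}\varphi^2dx$. The same argument applies to $-u$. Hence $\varphi^2v$ is integrable on $\{|u|\le Z\}$ for every $Z>0$. As $u$ is finite everywhere, dominated convergence gives
\begin{equation}\label{slab}
\lim_{Z\to\infty}\int_{\{Z\le|u|\le Z+1\}}\varphi^2v\,dx=0.
\end{equation}

\medskip
\emph{Step 2.} We derive an integral inequality for a bounded function of $v$.

Let $y=v^{-1/2}$. By Lemma \ref{lem:id},
\[
\cL y=-\frac12|A|^2y-\frac{|\nabla y|^2}y.
\]
Let $\Phi=\Phi(y)=(K^{-1/2}-y)_+^q$. As a function of $y\ge0$, it is $C^2$, convex and nonincreasing, and it satisfies $\Phi\le|\Phi'|/q\le1$. Both $\Phi$ and $\Phi'$ vanish exactly where $v\le K$. We have
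\[
\cL\Phi\ge|\Phi'|\left(\frac12|A|^2y+\frac{|\nabla y|^2}y\right).
\]
Let $\chi\ge0$ be Lipschitz with compact support. By \eqref{divform} and \eqref{H},
\[
\int\chi^2\,\cL\Phi\;v\,dx=-2\int\chi\,\nabla\chi\cdot\nabla\Phi\;v\,dx-\lambda\int\Phi\,(\chi^2H+2\chi\,\xi\cdot D\chi)\,dx.
\]
Moreover, $2\chi|\nabla\chi||\nabla\Phi|\le|\Phi'|(\chi^2|\nabla y|^2/y+y|\nabla\chi|^2)$. The terms containing $|\nabla y|^2$ cancel. Using \eqref{coercive} and $yv=\sqrt v$, we obtain
\begin{equation}\label{main}
\int|\Phi'|\sqrt v\left(\frac{\delta^2}{2n}\chi^2-|\nabla\chi|^2\right)dx\le\lambda\int\Phi\,(\chi^2+2\chi|\xi\cdot D\chi|)\,dx.
\end{equation}

\medskip
\emph{Step 3.} We choose the multiplier.

Let $h(t)=\min\{1,(Z+1-|t|)_+\}$, and take $\chi=\varphi_R\,h(u)$. Then
\[
|\nabla\chi|^2\le2\varepsilon^2\varphi^2h^2+2\varphi^2|h'|^2,\qquad|\xi\cdot D\chi|\le\varepsilon\varphi h+\varphi|h'|v.
\]
We insert these bounds in \eqref{main} and let $R\to\infty$, which Step 1 allows. Since $\Phi\le|\Phi'|\sqrt v/q$ and $2\varepsilon\le1$, we find
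\[
\left(\frac{\delta^2}{2n}-2\varepsilon^2-\frac{2\lambda}q\right)\int|\Phi'|\sqrt v\,\varphi^2h(u)^2\,dx\le2(q+\lambda)\int_{\{Z\le|u|\le Z+1\}}\varphi^2v\,dx.
\]
The coefficient on the left equals $\delta^2/(4n)$. Letting $Z\to\infty$ and using \eqref{slab}, we conclude that $\Phi'(y)\equiv0$. Thus $v\le K$, and $K>\lambda$ was arbitrary.
\end{proof}

By Proposition \ref{prop:grad}, we have $\lambda^{-2}I_n\le a\le I_n$. Consequently, the compactness statement of Lemma \ref{lem:compact} applies to all solutions.

\begin{proposition}\label{prop:convex}
Every solution of \eqref{eq} is convex.
\end{proposition}

\begin{proof}
Let $B=A/s$. By Lemma \ref{lem:id},
\begin{equation}\label{B}
\cL B+2\nabla\log s\cdot\nabla B=-sB^2.
\end{equation}
Let $\kappa$ be the infimum over $\Sigma$ of the least eigenvalue of $B$. It is finite by Lemma \ref{lem:compact}. Suppose that $\kappa<0$. After replacing $u$ by a limit of translates $u(\cdot+x_j)-u(x_j)$, we may assume that the infimum is attained at a point, with a unit eigenvector $\tau$.

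Extend $\tau$ by parallel transport along the geodesics issuing from that point. The function $B(\tau,\tau)$ has a local minimum there. Hence $(\nabla B)(\tau,\tau)=0$ and $(\Delta_\Sigma B)(\tau,\tau)\ge0$ at that point. Equation \eqref{B} now gives $0\le-s\kappa^2$, a contradiction.
\end{proof}

Propositions \ref{prop:grad} and \ref{prop:convex} prove Theorem \ref{thm:grad}.

\section{The additive eigenvalue problem}\label{sec:eigen}

From now on $\lambda>1$, and $C,c$ denote positive constants that depend only on $n$ and $\lambda$. We use the following representation theorem; see \cite{CL}.

\begin{lemma}\label{lem:rep}
Every nonnegative solution of \eqref{helm} equals $W_\mu$ for a unique finite nonnegative Borel measure $\mu$ on $\Sph$.
\end{lemma}

Applying the lemma to a difference of two solutions, we see that
\begin{equation}\label{order}
W_\mu\le W_{\mu'}\ \text{ in }\R^n\qquad\Longleftrightarrow\qquad\mu\le\mu'.
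\end{equation}

For any $C^2$ function $f$, write $v=\sqrt{1+|Df|^2}$ and $\xi=Df/v$, and set
\[
Q[f]=D^2f(\xi,\xi)+\beta(\lambda-v)^2.
\]
Since $\beta(v^2-\lambda^2)-\beta(\lambda-v)^2=v-\lambda$, we have the identity
\begin{equation}\label{hopfcole}
F[f]=\frac{(\Delta-m^2)e^{\beta f}}{\beta e^{\beta f}}-Q[f].
\end{equation}
If $f$ is convex, then $Q[f]\ge0$. In particular, $F[\ol u_\mu]\le0$, as observed in \cite{MRR}.

\subsection{The measure of a solution}

\begin{proposition}\label{prop:major}
Let $u$ be a solution of \eqref{eq}, and let $w=e^{\beta u}$. Among the solutions of \eqref{helm} that lie above $w$, there is a least one, $W$. It satisfies $w\le W\le Cw$ in $\R^n$, and
\begin{equation}\label{mean}
\int_{\Sph}W(x_0+r\omega)\,d\sigma\le e^{C/r}\int_{\Sph}w(x_0+r\omega)\,d\sigma\qquad\text{for all }x_0\in\R^n,\ r\ge1.
\end{equation}
Moreover, the limit \eqref{trace} exists, and $W=W_{\mu[u]}$.
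\end{proposition}

\begin{proof}
By \eqref{hopfcole} and Theorem \ref{thm:grad},
\begin{equation}\label{weq}
\Delta w=(m^2+\beta Q)\,w,\qquad Q=Q[u]\ge0.
\end{equation}
Fix $x_0$, and use polar coordinates $x=x_0+r\omega$. Define
\[
J(r)=\int_{\Sph}w\,d\sigma,\qquad\langle f\rangle=\frac1{J(r)}\int_{\Sph}fw\,d\sigma,\qquad\Var(f)=\langle f^2\rangle-\langle f\rangle^2.
\]
The last two quantities are functions of $r$.

\medskip
\emph{Step 1.} We compare $J$ with $\psi$.

The function $\psi$ satisfies $\psi''+\frac{n-1}r\psi'=m^2\psi$ and $\psi(0)=1$. It is log-convex with $\psi'>0$ for $r>0$. Together with Laplace's method, this gives
\[
\frac{\psi'}\psi\ge c\qquad\text{and}\qquad0\le m-\frac{\psi'}\psi\le\frac Cr\qquad\text{for }r\ge1.
\]
By \eqref{weq}, $J''+\frac{n-1}rJ'=(m^2+\beta\langle Q\rangle)J$. Hence $r^{n-1}(J'\psi-J\psi')$ is nondecreasing, and it vanishes at $r=0$. Therefore
\[
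Y:=\frac{J'}J-\frac{\psi'}\psi\ge0.
\]
On the other hand, $J'/J=\beta\langle u_r\rangle\le m$. For $r\ge1$, it follows that
\begin{equation}\label{Y}
0\le Y\le\frac Cr,\qquad0\le k-\langle u_r\rangle\le\frac Cr.
\end{equation}
The two differential equations also give, for $r\ge1$,
\begin{equation}\label{riccati}
Y'=\beta\langle Q\rangle-\left(\frac{n-1}r+\frac{J'}J+\frac{\psi'}\psi\right)Y\le\beta\langle Q\rangle-cY.
\end{equation}

\medskip
\emph{Step 2.} We prove that
\begin{equation}\label{defect}
\int_r^\infty\langle Q\rangle\le\frac Cr\qquad\text{for }r\ge1.
\end{equation}

We begin with the radial derivatives. We have
\[
\frac d{dr}\langle u_r\rangle=\langle u_{rr}\rangle+\beta\Var(u_r).
\]
Both terms on the right are nonnegative, and $\langle u_r\rangle\le k$. By \eqref{Y},
\begin{equation}\label{radial}
\int_r^\infty\big(\langle u_{rr}\rangle+\beta\Var(u_r)\big)\le\frac Cr.
\end{equation}
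Since $0\le\lambda-v\le k-|Du|\le k-u_r$, we also have
\begin{equation}\label{speed}
\langle(\lambda-v)^2\rangle\le\Var(u_r)+(k-\langle u_r\rangle)^2\le\Var(u_r)+\frac C{r^2}.
\end{equation}

Next, let $T=Du-u_r\omega$ be the gradient of $u$ along the sphere $S=\partial B(x_0,r)$. The Hessian of $u|_S$ is the restriction of $D^2u-(u_r/r)I_n$ to the tangent space. By convexity, $\div_ST\ge-(n-1)k/r$. For a smooth function $f\ge0$, the identity $\int_S\div_S(fwT)=0$ therefore gives
\[
\beta\langle f|T|^2\rangle+\langle T\cdot\nabla^Sf\rangle\le\frac{(n-1)k}r\langle f\rangle.
\]
The choice $f=1$ yields $\langle|T|^2\rangle\le C/r$. For $f=|T|^2$, we have
\[
T\cdot\nabla^Sf=2D^2u(T,T)-\frac{2u_r}r|T|^2,
\]
and so
\begin{equation}\label{tangential}
2\langle D^2u(T,T)\rangle\le\frac{(n+1)k}r\langle|T|^2\rangle\le\frac C{r^2}.
\end{equation}
Finally, $\xi=(u_r\omega+T)/v$ and $D^2u\ge0$, so that $D^2u(\xi,\xi)\le2u_{rr}+2D^2u(T,T)$. Combining this with \eqref{radial}, \eqref{speed} and \eqref{tangential}, we obtain \eqref{defect}.

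\medskip
\emph{Step 3.} We construct $W$.

Integrating \eqref{riccati} and using \eqref{Y} and \eqref{defect}, we get $\int_r^\infty Y\le C/r$. Since $Y=(\log(J/\psi))'$, the quotient $J/\psi$ increases to a finite limit, and
\begin{equation}\label{limit}
\lim_{R\to\infty}\frac{J(R)}{\psi(R)}\le e^{C/r}\,\frac{J(r)}{\psi(r)}\qquad\text{for }r\ge1.
\end{equation}
Let $W^R$ solve $\Delta W^R=m^2W^R$ in $B(x_0,R)$ with boundary values $w$. By \eqref{weq} and the maximum principle, $W^R\ge w$, and $W^R$ is nondecreasing in $R$.

The mean of a solution of $\Delta W=m^2W$ over a sphere of radius $r$ is $\psi(r)$ times its value at the center. Thus $W^R(x_0)=J(R)/\psi(R)$, which is bounded. By the Harnack inequality, $W^R$ converges to a solution $W\ge w$ of \eqref{helm}.

Any solution of \eqref{helm} above $w$ lies above every $W^R$. Hence $W$ is the least such solution, and in particular it does not depend on $x_0$. Now \eqref{limit} and the mean value formula give \eqref{mean}. Taking $r=1$ and using $|Du|\le k$, we find $W(x_0)\le Cw(x_0)$.

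\medskip
\emph{Step 4.} We identify the measure.

By Lemma \ref{lem:rep}, $W=W_\mu$ for some $\mu\in\cM$. The kernels $e^{mr\,\omega\cdot\omega'}/\psi(r)$ form an approximate identity on $(\Sph,\sigma)$. Hence the measures $\psi(r)^{-1}W(r\omega)\,d\sigma$ converge weakly to $\mu$. By \eqref{mean} with $x_0=0$, the nonnegative measure $\psi(r)^{-1}(W-w)(r\omega)\,d\sigma$ has mass at most $(1-e^{-C/r})W(0)$, which tends to zero. Thus \eqref{trace} holds with $\mu[u]=\mu$.
\end{proof}

The constant in \eqref{mean} does not depend on $x_0$. This gives a comparison principle at infinity.

\begin{proposition}\label{prop:comp}
Let $u_1,u_2$ be solutions of \eqref{eq}. Then $u_1\le u_2$ if and only if $\mu[u_1]\le\mu[u_2]$.
\end{proposition}

\begin{proof}
The forward implication follows from \eqref{trace}. Conversely, suppose that $\mu[u_1]\le\mu[u_2]$. Let $w_i=e^{\beta u_i}$ and $W_i=W_{\mu[u_i]}$. By Proposition \ref{prop:major},
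\[
w_1\le W_1\le W_2\le Cw_2.
\]
Hence $M=\sup(u_1-u_2)$ is finite. Suppose that $M>0$, and choose points $x_j$ with $(u_1-u_2)(x_j)\to M$.

By Lemma \ref{lem:compact}, a subsequence of $u_i(\cdot+x_j)-u_2(x_j)$ converges to a solution for $i=1,2$. The difference of the two limits solves a linear uniformly elliptic equation without a zeroth order term, and it attains its maximum $M$ at the origin. By the strong maximum principle, it is identically $M$.

Thus, for any $r\ge1$ and all large $j$ in the subsequence,
\[
W_2\ge w_1\ge e^{\beta M/2}w_2\qquad\text{on }\partial B(x_j,r).
\]
Applying \eqref{mean} to $u_2$ with center $x_j$, we get $\beta M/2\le C/r$. This is false for large $r$.
\end{proof}

\subsection{The solution of a measure}

Fix $\mu\in\cM$. For $j\ge0$, divide $[-2,2)^n$ into half-open dyadic cubes of side $2^{2-j}$. Let $\cD_j$ be the family of those intersections of these cubes with $\Sph$ that have positive $\mu$-measure. Then $\cD_0=\{\Sph\}$. Each $E\in\cD_j$ has diameter at most $C2^{-j}$ and has at most $2^n$ children in $\cD_{j+1}$, which cover $E$ up to a $\mu$-null set. We write $\mu_E$ for the restriction of $\mu$ to $E$.

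\begin{lemma}\label{lem:sub}
Let $0\le i<N$ be integers, and let $E\in\cD_i$. There is a regular function $f$ such that
\[
\ol u_{\mu_E}-C2^{-i}\le f\le\ol u_{\mu_E}\qquad\text{and}\qquad F[f]\ge-C8^{-N}\qquad\text{in }\R^n.
\]
\end{lemma}

\begin{proof}
Let $K>0$ be a constant depending only on $n$ and $\lambda$, which will be fixed in Step 3. Set
\[
\beta_j=\beta(1+K2^{-j})\quad\text{for }j<N,\qquad\beta_N=\beta.
\]
For $G\in\cD_N$, let $f_G=\ol u_{\mu_G}$. For $G\in\cD_j$ with $j<N$, define recursively
\[
f_G=\frac1{\beta_j}\log\sum_{G'}e^{\beta_jf_{G'}},
\]
where $G'$ runs over the children of $G$. These functions are regular. We take $f=f_E$.

\medskip
\emph{Step 1.} We bound $f$.

For a family of at most $2^n$ real numbers $t_l$, H\"older's inequality gives
\[
0\le\frac1\beta\log\sum_le^{\beta t_l}-\frac1{\beta_j}\log\sum_le^{\beta_jt_l}\le\left(\frac1\beta-\frac1{\beta_j}\right)n\log2\le\frac{Kn\log2}\beta\,2^{-j}.
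\]
Since $W_{\mu_G}=\sum_{G'}W_{\mu_{G'}}$, downward induction on $j$ yields $0\le\ol u_{\mu_E}-f\le CK2^{-i}$.

\medskip
\emph{Step 2.} We express the derivatives of $f$ through a martingale.

Fix $x\in\R^n$. Choose a random chain $E=G_i\supset G_{i+1}\supset\dots\supset G_N$ by passing from $G\in\cD_j$ to its child $G'$ with probability $e^{\beta_j(f_{G'}(x)-f_G(x))}$. Then choose a point $\omega\in G_N$ with law $e^{m\,\omega\cdot x}\,d\mu_{G_N}/W_{\mu_{G_N}}(x)$. Set
\[
p_j=Df_{G_j}(x)\quad(i\le j\le N),\qquad p_{N+1}=k\omega,\qquad d_j=p_{j+1}-p_j.
\]
Differentiating the definition of $f_G$ once, we see that $(p_j)$ is a martingale starting at $p:=Df(x)$. In particular, $|p|\le k$. Both $p_j$ and $p_{j+1}$ lie in the closed convex hull of $kG_j$, so that
\begin{equation}\label{incr}
|d_j|\le C2^{-j}.
\end{equation}
Differentiating once more, we obtain
\[
D^2f_{G_j}(x)=\E\big[D^2f_{G_{j+1}}(x)+\beta_j\,d_j\otimes d_j\,\big|\,G_j\big]\qquad\text{for }j<N,
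\]
and $D^2f_{G_N}(x)=\beta\,\E[d_N\otimes d_N\,|\,G_N]$. Let $Z=k\omega-p=\sum_jd_j$. Martingale increments are orthogonal, and therefore
\begin{equation}\label{hess}
D^2f(x)=\sum_{j=i}^N\beta_j\,\E[d_j\otimes d_j]=\beta\,\E[Z\otimes Z]+\beta K\sum_{j=i}^{N-1}2^{-j}\,\E[d_j\otimes d_j].
\end{equation}

\medskip
\emph{Step 3.} We estimate $F[f]$ at $x$.

Write $v=\sqrt{1+|p|^2}$ and $\xi=p/v$. Since $\E Z=0$ and $|p+Z|=k$, we have
\[
\E|Z|^2=k^2-|p|^2=\lambda^2-v^2,\qquad2p\cdot Z=\E|Z|^2-|Z|^2.
\]
It follows that
\[
\E(\xi\cdot Z)^2\le\E(p\cdot Z)^2\le\E|Z|^4,\qquad(\lambda-v)^2\le(\lambda^2-v^2)^2\le\E|Z|^4.
\]
Consequently,
\[
\beta\tr\{a(p)\,\E[Z\otimes Z]\}+v-\lambda=-\beta\,\E(\xi\cdot Z)^2-\beta(\lambda-v)^2\ge-2\beta\,\E|Z|^4.
\]
As $a(p)\ge\lambda^{-2}I_n$, formula \eqref{hess} gives
\[
F[f](x)\ge\frac{\beta K}{\lambda^2}\sum_{j=i}^{N-1}2^{-j}\,\E|d_j|^2-2\beta\,\E|Z|^4.
\]
By H\"older's inequality and \eqref{incr},
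\[
|Z|^4\le\Big(\sum_{j\ge0}2^{-j/3}\Big)^3\sum_{j=i}^N2^j|d_j|^4\le C_1\sum_{j=i}^N2^{-j}|d_j|^2,
\]
where $C_1$ depends only on $n$ and $\lambda$, and not on $K$. We now fix $K=2\lambda^2C_1$. Then
\[
F[f](x)\ge-2\beta C_12^{-N}\,\E|d_N|^2\ge-C8^{-N}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:exist}
Let $V$ be the solution of $V_t=F[V]$ with $V(\cdot,0)=\ol u_\mu$ given by Lemma \ref{lem:cauchy}. As $t\to\infty$, $V(\cdot,t)$ decreases locally uniformly to a solution $u$ of \eqref{eq} with $\mu[u]=\mu$.
\end{proposition}

\begin{proof}
Since $F[\ol u_\mu]\le0$, comparison gives $V(\cdot,t)\le\ol u_\mu$. Comparing $V$ with its time translates, we see that $V$ is nonincreasing in $t$.

Let $E\in\cD_i$, and let $f$ be given by Lemma \ref{lem:sub}. Then $f\le\ol u_{\mu_E}\le\ol u_\mu$, and $f-C8^{-N}t$ is a subsolution. Hence
\[
V(\cdot,t)\ge\ol u_{\mu_E}-C2^{-i}-C8^{-N}t.
\]
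We let $N\to\infty$ with $t$ fixed. The case $i=0$ shows that $V\ge\ol u_\mu-C$. By the bounds of Lemma \ref{lem:cauchy}, $V(\cdot,t)$ converges in $C^\infty_{\rm loc}$ to a solution $u$ of \eqref{eq}, and
\[
e^{-C2^{-i}}W_{\mu_E}\le e^{\beta u}\le W_\mu\qquad\text{for all }i\ge0,\ E\in\cD_i.
\]
Let $\mu'=\mu[u]$. By Proposition \ref{prop:major}, $W_{\mu'}$ is the least solution of \eqref{helm} above $e^{\beta u}$. Therefore \eqref{order} gives
\[
e^{-C2^{-i}}\mu_E\le\mu'\le\mu.
\]
Restricting the first inequality to $E$ and summing over $E\in\cD_i$, we get $e^{-C2^{-i}}\mu\le\mu'$. Letting $i\to\infty$, we conclude that $\mu'=\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
The map $u\mapsto\mu[u]$ is well defined by Proposition \ref{prop:major}, injective by Proposition \ref{prop:comp}, and onto by Proposition \ref{prop:exist}. The first two of these propositions also give (i) and (ii).

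We prove (iii). Suppose that $\mu_j\to\mu$ weakly, so that $W_{\mu_j}\to W_\mu$ locally uniformly. By (i) and Lemma \ref{lem:compact}, every subsequence of $u_{\mu_j}$ has a further subsequence that converges to a solution $u$. We have $e^{\beta u}\le W_\mu$, and hence $\mu[u]\le\mu$. Passing to the limit in \eqref{mean} with $x_0=0$, we get
\[
\mu(\Sph)\le e^{C/r}\int_{\Sph}\frac{e^{\beta u(r\omega)}}{\psi(r)}\,d\sigma\qquad\text{for }r\ge1.
\]
Letting $r\to\infty$, we see that $\mu[u]$ has at least the mass of $\mu$. Thus $\mu[u]=\mu$, and $u=u_\mu$.

Conversely, suppose that $u_{\mu_j}\to u_\mu$ locally uniformly. By (i) at $x=0$, the masses of $\mu_j$ are bounded above and away from zero. Any weak limit point $\mu'$ therefore lies in $\cM$, and the first part shows that $u_{\mu'}=u_\mu$. Hence $\mu'=\mu$.
\end{proof}

\section{Asymptotic cones and symmetric cases}\label{sec:cases}

The characterization of $W_{\mu[u]}$ in Proposition \ref{prop:major} shows how the measure changes under a translation. For $y\in\R^n$ and $b\in\R$,
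\begin{equation}\label{transl}
u_\mu(\cdot+y)+b=u_{\mu'},\qquad d\mu'=e^{\beta b+m\,y\cdot\omega}\,d\mu.
\end{equation}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:cone}]
By Laplace's principle, $\ol u_\mu(Rx)/R\to h_{\supp\mu}(x)$. Thus (i) follows from Theorem \ref{thm:class}(i).

By Theorem \ref{thm:class}(ii) and \eqref{transl}, the bound $|u_{\mu'}-u_\mu|\le b$ is equivalent to $e^{-\beta b}\mu\le\mu'\le e^{\beta b}\mu$. This proves (ii).

A closed subset of $\Sph$ is the set of extreme points of its convex hull, so $h_\Gamma$ determines $\Gamma$. The solutions with asymptotic cone $h_\Gamma$ are therefore the $u_\mu$ with $\supp\mu=\Gamma$. Fix one such $\mu$. By \eqref{transl}, the translates of $u_\mu$ correspond to the measures $e^\ell\mu$ with $\ell$ affine.

If $\Gamma$ is affinely independent, then it is finite, and every function on $\Gamma$ is the restriction of an affine function. All solutions with this cone are then translates of $u_\mu$. Otherwise, some continuous function $g$ on $\Gamma$ is not such a restriction. In that case $u_{e^g\mu}$ has the cone $h_\Gamma$ and is not a translate of $u_\mu$. This proves (iii).
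\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:time}]
The function $V=U-\lambda t$ solves $V_t=F[V]$. By comparison, $|V-u_\mu|\le b$ for some constant $b$. By Lemma \ref{lem:cauchy}, a subsequence of $V(\cdot,\cdot+t_j)$ converges to a solution $\widetilde V$ on $\R^n\times\R$ with bounded derivatives and with $|\widetilde V-u_\mu|\le b$.

Let $M=\sup\widetilde V_t$. A limit of space-time translates of $\widetilde V$, normalized by constants, is a solution whose time derivative attains the value $M$ at $(0,0)$. By the strong maximum principle, this derivative equals $M$ for all $t\le0$. The oscillation in time of the limit is at most $2b$, so $M=0$. In the same way, $\inf\widetilde V_t=0$.

Thus $\widetilde V$ solves \eqref{eq}, and Corollary \ref{cor:cone}(ii) gives the first claim. The second follows from Proposition \ref{prop:exist} and comparison.
\end{proof}

\subsection{Examples}

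\begin{example}\label{ex:pyramid}
Let $\mu=\sum_l\alpha_l\delta_{\omega_l}$ be a finite sum with $\alpha_l>0$ and distinct $\omega_l$. The solution associated with $\alpha_l\delta_{\omega_l}$ is $L_l(x)=k\,\omega_l\cdot x+\beta^{-1}\log\alpha_l$. By Theorem \ref{thm:class},
\[
\max_lL_l\le u_\mu\le\frac1\beta\log\sum_le^{\beta L_l}.
\]
By Corollary \ref{cor:cone}(i), these pyramidal fronts are the only solutions whose asymptotic cone has finitely many faces.

Suppose that there are exactly two atoms. Then $|D\ol u_\mu|<k$, so $F[\ol u_\mu]<0$ by \eqref{hopfcole}, and $\ol u_\mu-u_\mu$ is not identically zero. By \eqref{transl}, this difference is invariant under translations orthogonal to $\omega_1-\omega_2$. Hence it does not tend to zero at infinity.
\end{example}

\begin{example}
By \eqref{trace} and uniqueness, $u_\mu$ is invariant under an orthogonal map if and only if $\mu$ is. The radially symmetric solutions are therefore $u_\sigma+b$ with $b\in\R$, and Theorem \ref{thm:class}(i) gives
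\[
u_\sigma(x)=k|x|-(n-1)\lambda\log|x|+O(1)\qquad\text{as }|x|\to\infty.
\]
More generally, let $d\ge0$, and suppose that $\mu(B(\omega,\rho))$ is comparable to $\rho^d$ for small $\rho$. Since
\[
W_\mu(R\omega)=e^{mR}\int_{\Sph}e^{-mR|\omega-\omega'|^2/2}\,d\mu(\omega'),
\]
we obtain $u_\mu(R\omega)=kR-d\lambda\log R+O(1)$ as $R\to\infty$. The logarithmic correction along a ray thus records the local dimension of $\mu$, which need not be an integer.
\end{example}

\section*{Appendix A}
\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

\begin{proof}[Proof of Lemma \ref{lem:id}]
The function $s$ is the vertical component of the upward unit normal of $\Sigma$, and $u$ is the height function. In an orthonormal frame,
\[
\nabla_i\nabla_ju=sA_{ij},\qquad\nabla_is=-A_{il}\nabla_lu.
\]
By the Codazzi equation,
\[
\nabla^2s=-\nabla_{\nabla u}A-sA^2.
\]
Taking the trace and using $H=\lambda s-1$, we get $\Delta_\Sigma s=-\lambda\nabla u\cdot\nabla s-s|A|^2$, which is the first identity. Simons' identity $\Delta_\Sigma A=\nabla^2H+HA^2-|A|^2A$ then gives
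\[
\Delta_\Sigma A=-\lambda\nabla_{\nabla u}A+(H-\lambda s)A^2-|A|^2A.
\]
Since $H-\lambda s=-1$, this is the second identity.
\end{proof}

\section*{Appendix B}
\setcounter{theorem}{0}
\renewcommand{\thetheorem}{B.\arabic{theorem}}

We record two standard consequences of the theory of uniformly elliptic and uniformly parabolic quasilinear equations.

\begin{lemma}\label{lem:compact}
Let $u$ be a solution of \eqref{eq} with $v\le\lambda$. For each $j\ge1$, $|D^ju|$ is bounded by a constant depending only on $j$, $n$ and $\lambda$. In particular, a sequence of such solutions that is bounded at one point has a subsequence converging in $C^\infty_{\rm loc}(\R^n)$ to a solution.
\end{lemma}

\begin{proof}
The equation is uniformly elliptic along $u$, and it is invariant under translations and under adding constants. Apply the interior H\"older estimate for the gradient \cite[Chapter 13]{GT} and the Schauder estimates \cite[Chapter 6]{GT} on unit balls.
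\end{proof}

\begin{lemma}\label{lem:cauchy}
Let $V_0$ be regular. The equation $V_t=F[V]$ has a smooth solution on $\R^n\times[0,\infty)$ with $V(\cdot,0)=V_0$, each of whose derivatives of positive order is bounded. Accordingly, $U=V+\lambda t$ solves \eqref{flow}. The comparison principle holds among smooth subsolutions and supersolutions with bounded first and second derivatives.
\end{lemma}

\begin{proof}
The difference of a subsolution and a supersolution in this class grows at most linearly and satisfies a linear parabolic inequality with bounded coefficients. The maximum principle therefore gives comparison.

For existence, let $L=\sup|DV_0|$, and modify $a(p)$ for $|p|\ge L+1$ so that it becomes uniformly elliptic with bounded derivatives. The theory in \cite[Chapters V and VI]{LSU}, applied to $V-V_0$, solves the modified equation on every finite time interval. Comparison with spatial translates gives $|DV|\le L$, so the modification is never active. The interior gradient H\"older estimates and Schauder estimates then give bounds that are uniform in time.
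\end{proof}

\end{document}
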